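\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\po}{\preccurlyeq}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Ribb}{\operatorname{Ribb}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\R}{\mathbb R}
\newcommand{\Lo}{\otimes^{\mathbf L}}

\title{Minimal positive standardizers and ribbons\\ in arbitrary Artin-Tits groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

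\begin{abstract}
A standardizer of a parabolic subgroup $P$ of an Artin-Tits group is an element that conjugates $P$ to a standard parabolic subgroup. In spherical type, Cumplido showed that the minimal positive standardizer is the denominator of the $pn$-normal form of an element $c_P$. We extend this to every parabolic subgroup of every Artin-Tits group, and we show that a positive standardizer exists exactly when that normal form does. On the way we prove, for all Artin-Tits groups, that bounded pairs of elements have a gcd and an lcm, and that Godelle's ribbon conjecture holds.
\end{abstract}

\section{Introduction}

Let $(m_{st})$ be a Coxeter matrix on a finite set $S$, with Coxeter group $W$. Its Artin-Tits group is
$$A=\langle \sigma_s,\ s\in S \mid \underbrace{\sigma_s\sigma_t\cdots}_{m_{st}}=\underbrace{\sigma_t\sigma_s\cdots}_{m_{st}}\ \text{ for } s\ne t,\ m_{st}<\infty\rangle .$$
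The generators span the monoid $A^+$ of \emph{positive} elements, and the \emph{prefix order} on $A$ is given by $g\po h\Leftrightarrow g^{-1}h\in A^+$. For $X\subseteq S$, the subgroup $A_X=\langle\sigma_s,\ s\in X\rangle$ is called \textbf{standard parabolic}, and its conjugates are called \textbf{parabolic}. Two elements $s,t\in S$ are \emph{adjacent} if $m_{st}\ge3$, and $X$ is \emph{spherical} if $W_X$ is finite. In that case $A_X$ has a Garside element $\Delta_X$, and $c_X$ denotes the first of $\Delta_X,\Delta_X^2$ that is central in $A_X$.

\begin{definition}
A \textbf{standardizer} of a parabolic subgroup $P$ is an element $g\in A$ such that $g^{-1}Pg$ is standard. We write $\St(P)$ for the set of standardizers. A positive standardizer is \textbf{minimal} if it is a prefix of all the positive standardizers.
\end{definition}

Lee and Lee (2008) found minimal standardizers for curve systems in braid groups. Cumplido gave a formula for them in spherical type. An expression $ab^{-1}$ is a \emph{$pn$-normal form} if $a$ and $b$ are positive and have no non-trivial common suffix.

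\begin{theorem}[Cumplido, 2019]\label{cumplido}
Let $A$ be of spherical type, let $P=\alpha A_X\alpha^{-1}$ and let $c_P=\alpha c_X\alpha^{-1}$. If $c_P=ab^{-1}$ is in $pn$-normal form, then $b$ is the minimal standardizer of $P$.
\end{theorem}

The aim of this paper is to remove the hypothesis on $A$, without putting any on $P$. There are two obstacles. First, a positive standardizer need not exist: in the free group on $\sigma_1,\sigma_2$, the subgroup $\sigma_1^{-1}\langle\sigma_2\rangle\sigma_1$ has none. Second, $c_X$ is only defined for spherical $X$. We deal with the latter by adding one generator.

\begin{definition}\label{defc}
Let $P=\alpha A_X\alpha^{-1}$. Let $X_\infty$ be the union of the non-spherical connected components of $X$, and let $X_f=X\setminus X_\infty$. If $X_\infty=\emptyset$, put $\widehat A=A$ and $c_P=\alpha c_X\alpha^{-1}$. Otherwise, let $X_\infty^\perp$ be the set of elements of $S\setminus X_\infty$ adjacent to no element of $X_\infty$. Let $\widehat A$ be the Artin-Tits group on $S\sqcup\{0\}$ with $m_{0s}=2$ for $s\in X_\infty\cup X_\infty^\perp$ and $m_{0s}=\infty$ for the other $s\in S$. Put $c_P=\alpha\, c_{X_f\cup\{0\}}\,\alpha^{-1}\in\widehat A$.
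\end{definition}

We will see that $\widehat A$ and $c_P$ depend only on $P$. Our main result is the following.

\begin{theorem}\label{main}
Let $P$ be a parabolic subgroup of an arbitrary Artin-Tits group $A$.
\begin{enumerate}
\item An element $g\in A$ is a standardizer of $P$ if and only if $g^{-1}c_Pg$ is positive.
\item $P$ has a positive standardizer if and only if $c_P$ has a $pn$-normal form in $\widehat A$.
\item If $c_P=ab^{-1}$ is in $pn$-normal form, then $b\in A^+$ and $b$ is the minimal standardizer of $P$.
\end{enumerate}
\end{theorem}

Theorem~\ref{cumplido} rests on the lattice structure of $A$ and on the description of conjugators by ribbons. We prove both in general.

\begin{theorem}\label{lattice}
In any Artin-Tits group, two elements with a common lower bound for $\po$ have a greatest one, and two elements with a common upper bound have a least one. Every element of $A^+(A^+)^{-1}$ has a unique $pn$-normal form.
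\end{theorem}

Dehornoy (2016) identified the uniqueness of such fractions with the depth~$4$ case of his semi-convergence conjecture.

Let $Y\subseteq S$ and $t\in S\setminus Y$, and suppose that the component $Y(t)$ of $Y\cup\{t\}$ containing $t$ is spherical. The \emph{elementary ribbon} $r=\Delta_{Y(t)\setminus\{t\}}^{-1}\Delta_{Y(t)}$ satisfies $r^{-1}\{\sigma_s\}_{s\in Y}\,r=\{\sigma_s\}_{s\in Y'}$ for some $Y'\subseteq Y\cup\{t\}$. We view $r$ as an edge from $Y$ to $Y'$, and $r^{-1}$ as the reverse edge. Let $\Ribb(X,Y)\subseteq A$ be the set of products along edge paths from $X$ to $Y$.

\begin{theorem}\label{ribbon}
Let $A$ be any Artin-Tits group, $X,Y\subseteq S$ and $g\in A$. Then $gA_Yg^{-1}\subseteq A_X$ if and only if $g\in A_X\Ribb(Z,Y)$ for some $Z\subseteq X$. In particular, $g^{-1}A_Xg=A_Y$ if and only if $g\in A_X\Ribb(X,Y)$.
\end{theorem}

This is the ribbon property conjectured by Godelle (2007). It was known in spherical type (Paris, 1997; Godelle, 2003a), in type FC (Godelle, 2003b) and in dimension two (Godelle, 2007). See Cumplido (2022), where it is a hypothesis in the solution of the conjugacy stability problem, and Garnier, Heng, Licata and Yacobi (2025). Theorem~\ref{ribbon} contains the theorem of Blufstein and Paris (2023) on parabolic subgroups inside parabolic subgroups.

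Our method owes much to the recent proofs of the $K(\pi,1)$ conjecture and of the parabolic intersection conjecture (OpenAI, 2026a, 2026b). From them come the use of a framing vertex, the comparison of weighted dimensions with harmonic vectors, the convex hulls of dimensions of submodules, and the lowering of paths. Corollary~\ref{stab} is a version of the stabilizer theorem of the second paper. We work with a single cohomology module, and we treat ties by Proposition~\ref{transport} instead of their isolated-layer obstruction. This gives a connectedness theorem that also applies to unframed complexes, as Theorem~\ref{lattice} requires. No result of those two papers is assumed. To our knowledge, Theorems~\ref{main}, \ref{lattice} and~\ref{ribbon} are new in this generality.

Section~2 sets up an action of $A$ on a derived category. Section~3 proves the connectedness theorem. Sections~4, 5 and~6 prove Theorems~\ref{lattice}, \ref{ribbon} and~\ref{main}, respectively.

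\section{Preliminaries about monoids and preprojective algebras}

We use the following classical facts. The Artin-Tits monoid embeds in $A$ (Paris, 2002). The subgroup $A_X$ is the Artin-Tits group on $X$, and $A_X\cap A_Y=A_{X\cap Y}$ (van der Lek, 1983). In $A^+$, two elements have a gcd $\wedge$, and they have an lcm $\vee$ if they have a common multiple. The $\sigma_s$ with $s\in X$ have a common multiple exactly when $X$ is spherical, and then their lcm on either side is $\Delta_X$. Conjugation by $\Delta_X$ permutes these generators, and $A_X$ is a lattice for the order defined by $A_X^+$ (Brieskorn and Saito, 1972). We carry this lattice structure to each coset $gA_X$ by translation.

For a reduced word $w=s_1\cdots s_n$ in $W$, put $\overline w=\sigma_{s_1}^{-1}\cdots\sigma_{s_n}^{-1}$; this depends only on $w$. A \emph{path} in $A$ is a path in the Cayley graph, with edges joining $g$ to $g\sigma_s^{\pm1}$. Put $\kappa_{ss}=0$ and $\kappa_{st}=2\cos(\pi/m_{st})$ for $s\neq t$, which is $2$ if $m_{st}=\infty$. A set $T$ is spherical if and only if all eigenvalues of $(\kappa_{st})_{s,t\in T}$ are smaller than $2$ (Bourbaki, 1968).

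\subsection*{Unfolding}

We first pass to a graph without labels, following Crisp (1999), Paris (2002) and Heng and Licata (2024). Let $\Lambda$ be the product of the sets $\{1,\dots,m_{st}-1\}$ over all pairs $\{s,t\}$ with $4\le m_{st}<\infty$. We build a graph on $S\times\Lambda$, and say that $(s,\lambda)$ lies \emph{over} $s$. For $s\ne t$, join $(s,\lambda)$ to $(t,\mu)$
\begin{itemize}
\item by one edge if $m_{st}=3$ and $\lambda=\mu$;
\item by two edges if $m_{st}=\infty$ and $\lambda=\mu$;
\item by one edge if $4\le m_{st}<\infty$, $|\lambda_{st}-\mu_{st}|=1$, and all other coordinates agree.
\end{itemize}
Let $\omega(\lambda)>0$ be proportional to $\prod\sin(\pi\lambda_{st}/m_{st})$, with $\sum_\lambda\omega(\lambda)=1$. The addition formula for the sine gives
\begin{equation}\label{weights}
\sum_{\lambda}\omega(\lambda)\cdot\#\{\text{edges between $(s,\lambda)$ and $(t,\mu)$}\}=\kappa_{st}\,\omega(\mu).
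\end{equation}
Let $\widetilde A$ be the Artin-Tits group with generators $\tau_i$, $i\in S\times\Lambda$, and labels $2,3,\infty$ for pairs joined by $0,1,2$ edges. We write $\delta_J$ for the Garside element of a spherical set $J\subseteq S\times\Lambda$.

If $m_{st}<\infty$, the graph over $\{s,t\}$ is a disjoint union of paths with $m_{st}-1$ vertices. In the braid group of such a path, the products of the even and of the odd generators satisfy the Artin relation of length $m_{st}$, and both sides equal the half twist. Hence $\sigma_s\mapsto\prod_\lambda\tau_{(s,\lambda)}$ defines a homomorphism $A\to\widetilde A$. On a spherical $A_X$ it is an LCM-homomorphism, so the set $\widetilde X$ of vertices over $X$ is spherical and $\Delta_X\mapsto\delta_{\widetilde X}$ (Crisp, 1999).

Now fix $F\subseteq S$. Add a vertex $\circ$, joined by one edge to each vertex over $S\setminus F$. Then add a vertex $*$, joined by two edges to every other vertex. The resulting graph $Q$ is connected and is not a Dynkin graph.

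\subsection*{The action}

Let $\Pi$ be the completed preprojective algebra of $Q$ over $\overline{\mathbb F}_2$. In characteristic $2$ its relations have no signs, so automorphisms of $Q$ act on $\Pi$. Let $e_i$ and $L_i$ be the idempotent and the simple module at a vertex $i$, and let $I_i=\Pi(1-e_i)\Pi$, so that $\Pi/I_i=L_i$. For a left module $M$, put $M_i=e_iM$, and let $\widetilde M_i$ be the direct sum of the $M_j$ over all edges from $i$ to some $j$. The arrows give maps
$$M_i\xrightarrow{\ p_i\ }\widetilde M_i\xrightarrow{\ q_i\ }M_i,\qquad q_ip_i=0.$$
Let $\D$ be the bounded derived category of $\Pi$-modules, and $\D^{\le N}$ the class of complexes without cohomology above degree $N$. A complex is \emph{finite} if its total cohomology has finite dimension. Its \emph{support} is the set of vertices at which the cohomology is non-zero.

\begin{proposition}[Buan, Iyama, Reiten and Scott, 2009]\label{birs}
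The module $L_i$ has the standard projective resolution $0\to\Pi e_i\to\bigoplus_j\Pi e_j\to\Pi e_i$, with one middle summand for each edge at $i$, and likewise as a right module. The ideal $I_i$ is a tilting bimodule, so $I_i\Lo-$ is an autoequivalence of $\D$, with inverse $\mathbf R\!\Hom(I_i,-)$. If $i_1\cdots i_n$ is a reduced word for an element $w$ of the Coxeter group of $Q$, then multiplication gives $I_{i_1}\Lo\cdots\Lo I_{i_n}\cong I_{i_1}\cdots I_{i_n}$, and this ideal $I_w$ depends only on $w$.
\end{proposition}

So $\widetilde A$, and through it $A$, acts on $\D$ up to isomorphism by $\tau_i=I_i\Lo-$. The action preserves perfect complexes and finite complexes. The resolution of $L_i$ gives the following at once.

\begin{itemize}
\item[(T1)] There is a triangle $\tau_iK\to K\to L_i\Lo K$. Thus $\tau_i$ does not change the cohomology at vertices $j\ne i$. If $K$ is perfect, the last term is finite.
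\item[(T2)] $\tau_iL_i\cong L_i[1]$, and $\tau_iL_j\cong L_j$ if $j\ne i$ is not joined to $i$.
\item[(T3)] If $K\in\D^{\le N}$ and $M=H^N(K)$, then $\tau_iK\in\D^{\le N}$ and $H^N(\tau_iK)=I_i\otimes M$. This module is obtained from $M$ by replacing $M_i$ with $\operatorname{coker}p_i$, $q_i$ with the projection, and $p_i$ with the map induced by $p_iq_i$.
\end{itemize}

\begin{lemma}\label{cap}
Let $J\subseteq S\times\Lambda$ be spherical. Then $\delta_J^{-1}K\in\D^{\le N}$ if and only if $K\in\D^{\le N}$ and $H^N(K)$ has no quotient $L_i$ with $i\in J$.
\end{lemma}

\begin{proof}
Each $\tau_i$ with $i\in J$ is a prefix of $\delta_J$, so the condition is necessary by (T3).

For the converse, suppose first that $J=\{i\}$, and that the top degree $n$ of $K'=\tau_i^{-1}K$ exceeds $N$. Then $I_i\otimes H^n(K')=H^n(K)=0$, so $H^n(K')$ is a sum of copies of $L_i$. We get a non-zero map $K'\to L_i[-n]$, hence by (T2) a non-zero map $K\to L_i[1-n]$. As $n-1\ge N$, this contradicts the hypothesis.

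In general write $\delta_J=\tau_{i_1}\cdots\tau_{i_n}$, put $u=\tau_{i_1}\cdots\tau_{i_{k-1}}$, and assume that $u^{-1}K\in\D^{\le N}$. By Proposition~\ref{birs}, $B=uL_{i_k}$ is the module $I_{i_1\cdots i_{k-1}}/I_{i_1\cdots i_k}$. It is finite and supported on $J$. So $\Hom(u^{-1}K,L_{i_k}[-N])=\Hom(H^N(K),B)=0$, and the first case gives $(u\tau_{i_k})^{-1}K\in\D^{\le N}$.
\end{proof}

For $E\in\D$ we define
$$\Omega_N(E)=\{g\in A\mid g^{-1}E\in\D^{\le N}\}.$$

\begin{lemma}\label{ideal}
The set $\Omega=\Omega_N(E)$ is closed downwards for $\po$. If $a,b\in A^+$ have a common multiple and $ga,gb\in\Omega$, then $g(a\vee b)\in\Omega$. In particular, if $T$ is spherical, $\Omega\cap gA_T$ is closed under the joins of $gA_T$. The same holds with $\widetilde A$ in place of $A$.
\end{lemma}

\begin{proof}
The first claim follows from (T3). For the second we use induction on the length of $a\vee b$. We may assume $\sigma_s\po a$ and $\sigma_t\po b$, possibly with $s=t$. Lemma~\ref{cap} gives $gd\in\Omega$ for $d=\sigma_s\vee\sigma_t$. Induction from the base point $g\sigma_s$ gives $g(a\vee d)\in\Omega$. Induction from $g\sigma_t$ then gives $g(a\vee d\vee b)=g(a\vee b)\in\Omega$. The third claim follows by starting from a common lower bound in $gA_T$.
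\end{proof}

\section{Lowering paths}

A \emph{test complex} is either $L_\circ$ or a finite sum $h_1\Pi\oplus\dots\oplus h_k\Pi$ with $h_1,\dots,h_k\in A$. This section is devoted to the following result.

\begin{theorem}\label{connected}
If $E$ is a test complex and $N\ge0$, any two elements of $\Omega_N(E)$ are joined by a path in $\Omega_N(E)$.
\end{theorem}

We fix a test complex $E$ and an integer $N\ge1$. If $E=L_\circ$ we also allow $N=0$. Put $\Omega=\Omega_N(E)$ and $M(g)=H^N(g^{-1}E)$ for $g\in\Omega$. By (T1), $M(g)$ has finite dimension and vanishes at $*$. Its dimension at $\circ$ is $1$ if $N=0$, and $0$ otherwise.

\subsection{Heights}

For a finite-dimensional module $M$, define $x(M)\in\R^S$ by $x_s(M)=\sum_\lambda\omega(\lambda)\dim M_{(s,\lambda)}$, and put $x(g)=x(M(g))$. For $v\in\R^S$ let
$$n_s(v)=\beta_s+\sum_t\kappa_{st}v_t,\qquad\text{where }\beta_s=1\text{ if $N=0$ and $s\notin F$, and }\beta_s=0\text{ otherwise.}$$
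By \eqref{weights}, $n_s(x(M))=\sum_\lambda\omega(\lambda)\dim\widetilde M_{(s,\lambda)}$ whenever $M$ has the same dimensions as $M(g)$ at $\circ$ and $*$. So if $g$ and $g'=g\sigma_s^{\pm1}$ lie in $\Omega$, (T3) gives
\begin{equation}\label{edge}
x_t(g')=x_t(g)\ \text{ for }t\ne s,\qquad x_s(g)+x_s(g')\ge n_s(x(g)).
\end{equation}

Vectors are compared coordinatewise. A vector $y\ge0$ is \emph{subharmonic} if $2y_s\le n_s(y)$ for all $s$, and it is \emph{harmonic at $s$} if equality holds at $s$. Subharmonic vectors form a closed set that contains $0$ and is stable under coordinatewise maxima. So there is a largest subharmonic vector $y(g)\le x(g)$. We put
$$h(g)=\sum_s y_s(g),\qquad T(g)=\{s\in S\mid y_s(g)<x_s(g)\}.$$
The \emph{height} $h(g)$ is a non-decreasing function of the dimension vector of $M(g)$. Every infinite sequence of non-negative integer vectors has a term that is at most some later term (Dickson's lemma). Hence the set of heights is well ordered.

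\begin{definition}
Let $y$ be subharmonic. A \textbf{$y$-cell} is a coset $R=gA_T$, where $g\in\Omega$, $T$ is spherical, $y$ is harmonic on $T$, and $x_s(g)=y_s$ for $s\notin T$. The last condition then holds for all elements of $R\cap\Omega$. An element $z\in R\cap\Omega$ is \textbf{low} if $x_s(z)<y_s$ for some $s$.
\end{definition}

\begin{lemma}\label{cells}
Let $g\in\Omega$.
\begin{enumerate}
\item $R(g)=gA_{T(g)}$ is a $y(g)$-cell.
\item A low element $z$ of a $y$-cell has $h(z)<\sum_s y_s$.
\item Let $g'=g\sigma_s^{\pm1}\in\Omega$. If $h(g')<h(g)$, then $g'$ is a low element of $R(g)$.
\item If instead $h(g')=h(g)$, then $y(g')=y(g)$, and there is a $y(g)$-cell $gA_T$ with $s\in T$ that contains $R(g)$ and $R(g')$. If $s\notin T(g)\cup T(g')$, then $s$ is adjacent to no element of $T(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. If $y(g)$ were not harmonic at some $s\in T(g)$, we could increase its $s$-coordinate. If $T(g)$ were not spherical, the Perron--Frobenius theorem would give a non-zero $v\ge0$ supported on $T(g)$ with $2v_s\le\sum_t\kappa_{st}v_t$ for all $s$, and we could add a small multiple of $v$ to $y(g)$. Both contradict maximality.

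2. Let the cell be $zA_T$. The vector $v=\max(y(z)-y,0)$ is supported on $T$ and satisfies $2v_s\le\sum_t\kappa_{st}v_t$. As $T$ is spherical, $v=0$. So $y(z)\le y$, and $y(z)\ne y$ because $z$ is low.

3 and 4. Put $y=y(g)$. If $y\not\le x(g')$, then $x_s(g')<y_s$, and \eqref{edge} gives $x_s(g)>n_s(y)-y_s\ge y_s$. Thus $s\in T(g)$, $g'$ is a low element of $R(g)$, and $h(g')<h(g)$. If $y\le x(g')$, then $y\le y(g')$. This proves 3 and the first claim of 4.

Now let $y(g')=y$. The sets $T(g)$ and $T(g')$ differ at most by $s$. If one of them contains $s$, take it as $T$. Otherwise $x_s(g)=x_s(g')=y_s$, and \eqref{edge} gives $2y_s\ge n_s(x(g))\ge n_s(y)\ge2y_s$. So $y$ is harmonic at $s$, and no element of $T(g)$ is adjacent to $s$. We can take $T=T(g)\cup\{s\}$.
\end{proof}

\subsection{Low elements of a cell}

Fix a $y$-cell $R=gA_T$. The finite group $W_T$ acts on $\R^T$, where $s$ replaces $v_s$ by $\sum_{t\in T}\kappa_{st}v_t-v_s$. On the dual space, $(s\eta)_s=-\eta_s$ and $(s\eta)_t=\eta_t+\kappa_{st}\eta_s$ for $t\ne s$. The chambers $wC$, where $C=\{\theta\ge0\}$, cover the dual space. We have $\eta_s\ge0$ on $wC$ exactly when $sw$ is longer than $w$, and then $\overline{sw}=\sigma_s^{-1}\overline w$.

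For $z\in R\cap\Omega$ define the convex, positively homogeneous function
$$\psi_z(\eta)=\max_{M'}\ \langle\eta,\ x(M(z)/M')-y\rangle,$$
where $M'$ runs over the submodules of $M(z)$ supported over $T$. Notice that $x(M(z)/M')-y\in\R^T$. The equality in the first part of the next lemma is a form of the reflection rule for Harder--Narasimhan polytopes (Baumann, Kamnitzer and Tingley, 2014).

\begin{lemma}\label{psi}
Let $z\in R\cap\Omega$.
\begin{enumerate}
\item If $s\in T$, $z\sigma_s\in\Omega$ and $\eta_s\ge0$, then $\psi_{z\sigma_s}(s\eta)=\psi_z(\eta)\le\psi_z(s\eta)$.
\item If $w\in W_T$ and $\theta\in C$, then $\psi_z(w\theta)=\langle\theta,x(z\overline w)-y\rangle$. Hence $z\overline w$ is low if and only if $\psi_z$ takes a negative value on $wC$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Put $M=M(z\sigma_s)$. Then $M(z)$ is obtained from $M$ by the operation (T3) at all vertices $i$ over $s$. Choose subspaces $M'_j\subseteq M_j$ at the vertices not over $s$, zero at those not over $T$, and stable under the arrows between these vertices. The family extends to a submodule of $M$ if and only if $p_iq_i(\widetilde M'_i)\subseteq\widetilde M'_i$ for all $i$ over $s$. The extensions are then given by $q_i(\widetilde M_i')\subseteq M'_i\subseteq p_i^{-1}(\widetilde M'_i)$. The map $p_iq_i$ is the same for $M$ and $M(z)$, so the same families extend in both modules.

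Fix such a family, and let $l_i$ be the rank of $M_i\to\widetilde M_i/\widetilde M'_i$. We compare the dimensions at $i$ of the corresponding quotients. For $M$, the least one is $l_i$. For $M(z)$, the greatest one is
$$\dim\widetilde M_i/(\widetilde M_i'+\operatorname{im}p_i)=\dim(\widetilde M_i/\widetilde M'_i)-l_i,$$
and the least one is at most $l_i$, because the new outgoing map has image inside $\operatorname{im}p_i$.

Let $v$ be the value of $x-y$ on the smallest quotient of $M$. Since $y$ is harmonic at $s$, its value on the largest quotient of $M(z)$ is $sv$. So this family contributes $\langle s\eta,v\rangle=\langle\eta,sv\rangle$ to both $\psi_{z\sigma_s}(s\eta)$ and $\psi_z(\eta)$, and at least as much to $\psi_z(s\eta)$.

2. For $w=1$ the maximum is attained at $M'=0$. If $w=sw'$ is longer than $w'$, part 1 gives $\psi_z(w\theta)=\psi_{z\sigma_s^{-1}}(w'\theta)$, and we use induction.
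\end{proof}

\begin{proposition}\label{lowconn}
If $z\po z'$ in $R\cap\Omega$ and $\psi_z$ takes a negative value, then so does $\psi_{z'}$. Any two low elements of $R$ are joined by a path of low elements.
\end{proposition}

\begin{proof}
Let $\Gamma_z$ be the set of low elements of the form $z\overline w$ with $w\in W_T$. The chambers that meet the open convex set $\{\psi_z<0\}$ are connected by galleries, so $\Gamma_z$ is connected by paths.

Suppose that $\Gamma_z\ne\emptyset$ and $z\sigma_s\in\Omega$, with $s\in T$. By Lemma~\ref{psi}, $\psi_z$ is negative at some $\eta$ with $\eta_s>0$. If $\eta\in wC$, then $z\overline w=z\sigma_s\overline{sw}$ lies in $\Gamma_z\cap\Gamma_{z\sigma_s}$. The first claim follows by induction. For the second, go up from both low elements to their join, which lies in $\Omega$ by Lemma~\ref{ideal}.
\end{proof}

\begin{proposition}\label{transport}
Let $R'=gA_{T'}\subseteq R=gA_T$ be $y$-cells, with $g\in\Omega$. If $R'$ has no low element, then neither has $R$.
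\end{proposition}

\begin{proof}
We use induction on $|T|$, and we may assume $T'\ne T$. Let $z\in R\cap\Omega$ and $\eta=w\theta\ne0$, with $\theta\in C$. Put $J=\{t\in T\mid\theta_t=0\}\subsetneq T$ and $R_z(\eta)=z\overline wA_J$. This coset does not depend on the choice of $w$. Call $\eta$ \emph{safe for $z$} if $R_z(\eta)$ is a $y$-cell without low elements.

Suppose that some $\eta$ is safe for $z$. By Lemma~\ref{psi}, $\psi_z(\eta)=0$ and $\psi_z\ge0$ on all chambers containing $\eta$. By convexity, $\psi_z\ge0$ everywhere, and $\mathcal Z=\psi_z^{-1}(0)$ is a convex cone. For $\xi\in\mathcal Z\setminus\{0\}$, Lemma~\ref{psi} shows that $R_z(\xi)$ is a $y$-cell. If $\xi'\in\mathcal Z$ is close to $\xi$, then $R_z(\xi')\subseteq R_z(\xi)$. By induction, safety is therefore locally constant on $\mathcal Z\setminus\{0\}$. This set is connected unless $\mathcal Z$ is a line.

\emph{Claim: if $z$ has a safe vector, $s\in T$ and $z\sigma_s\in\Omega$, then $z\sigma_s$ has a safe vector.}

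Let $\eta$ be safe for $z$. If $\eta_s\ge0$, then $R_{z\sigma_s}(s\eta)=R_z(\eta)$ and we are done. If $\eta_s<0$, Lemma~\ref{psi} gives $s\eta\in\mathcal Z$, and it suffices to show that $s\eta$ is safe for $z$. This is clear unless $\mathcal Z$ is a line. In that case $s\eta=-\eta$, that is, $\eta_t=-\kappa_{st}\eta_s/2$ for $t\ne s$.

Let $M_0$ be the largest submodule of $M(z)$ supported over $T$, and let $T_0\subseteq T$ be the image of its support. Since $\psi_z(\pm\eta)=0$, the form $\eta$ vanishes on all the vectors $x(M(z)/M')-y$. Letting $M'$ run through a composition series of $M_0$, we get $\eta_t=0$ for $t\in T_0$. So $s\notin T_0$, and $s$ is adjacent to no element of $T_0$.

For $t\in T\setminus T_0$, the $t$-coordinate of $x(M(z)/M')-y$ does not depend on $M'$. As $\psi_z\ge0$, it is zero, so the $t$-th coordinate form lies in $\mathcal Z$. Since $\mathcal Z$ is a line, $T=T_0\cup\{s\}$. Thus $R_z(s\eta)=zA_{T_0}$ and $R_z(\eta)=z\sigma_s^{-1}A_{T_0}$. If $zu\in\Omega$ with $u\in A_{T_0}$, then $zu\sigma_s^{-1}=z\sigma_s^{-1}u$ lies in $R_z(\eta)\cap\Omega$ and is not low. By \eqref{edge} it has the same coordinates in $T_0$ as $zu$. So $zu$ is not low, and the claim is proved.

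Any $\theta\in C$ with zero set $T'$ is safe for $g$. By the claim, $\psi_z\ge0$ for every $z\in R\cap\Omega$ above $g$. If $R$ had a low element $z_1$, then $z=g\vee z_1$ would contradict Proposition~\ref{lowconn}.
\end{proof}

\subsection{Connectedness}

\begin{proposition}\label{peak}
Let $g,g'$ be joined by a path in $\Omega$, with $h(g')\le h(g)$. Then they are joined by a path in $\Omega$ on which $h\le h(g)$. If $h(g')<h(g)$, then $R(g)$ has a low element.
\end{proposition}

\begin{proof}
Consider first a path $g_1,\dots,g_n$ of constant height $c$. By Lemma~\ref{cells}, $y(g_k)$ is constant, and $R(g_k)$ and $R(g_{k+1})$ lie in a common cell. By Propositions~\ref{lowconn} and~\ref{transport}, if one of the $R(g_k)$ has a low element then all of them do, and all these low elements are joined by paths of height less than $c$.

Now choose a path from $g$ to $g'$ whose maximal height $c$ is least, and with the fewest vertices of height $c$. If $c>h(g)$, take a maximal subpath $g_1,\dots,g_n$ of height $c$. Its two neighbours on the path are low elements of $R(g_1)$ and $R(g_n)$, by Lemma~\ref{cells}. So the subpath can be bypassed, a contradiction. Hence $c=h(g)$. For the last claim, apply the first paragraph to the maximal initial subpath of height $h(g)$.
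\end{proof}

\begin{lemma}\label{kill}
If $N\ge1$ and $h(g)=0$, then $g\Delta_{T(g)}^{-1}\in\Omega_{N-1}(E)$.
\end{lemma}

\begin{proof}
The module $M(g)$ is supported over $T=T(g)$. Let $w_0$ be the longest element of $W_T$, so that $\overline{w_0}=\Delta_T^{-1}$ and $w_0C=-C$. In the $0$-cell $R(g)$, the function $\psi_g$ vanishes on $-C$: the maximum is attained at $M'=M(g)$. By Lemma~\ref{psi}, $x(g\Delta_T^{-1})=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{connected}]
Every path in $A$ lies in $\Omega_N(E)$ for large $N$. So it suffices to show, for $N\ge1$, that two elements of $\Omega_{N-1}(E)$ joined in $\Omega_N(E)$ are joined in $\Omega_{N-1}(E)$. They have height $0$, so by Proposition~\ref{peak} they are joined by a path $g_0,\dots,g_n$ of height $0$. The elements $g_k'=g_k\Delta_{T(g_k)}^{-1}$ lie in $\Omega_{N-1}(E)$, with $g_0'=g_0$ and $g_n'=g_n$. By Lemma~\ref{cells}, $g'_k$ and $g'_{k+1}$ lie in a common cell. Hence they have a common lower bound, and are joined through it in $\Omega_{N-1}(E)$.
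\end{proof}

\begin{corollary}\label{stab}
Let $E=L_\circ$ and $N=0$. If $g\in\Omega_0(L_\circ)$ and $h(g)=0$, then $g\in A_F$. The stabilizer of the isomorphism class of $L_\circ$ is $A_F$.
\end{corollary}

\begin{proof}
By Theorem~\ref{connected} and Proposition~\ref{peak}, $g$ is joined to $1$ by a path of height $0$. If an edge of this path is labelled $s$, then the zero vector is harmonic at $s$, by Lemma~\ref{cells}. So $\beta_s=0$, that is, $s\in F$. This applies in particular when $g$ fixes $L_\circ$. Conversely, $A_F$ fixes $L_\circ$ by (T2).
\end{proof}

\section{Detecting the prefix order}

The first step of the next proof is a test for prefixes of positive elements, in the spirit of Brav and Thomas (2011). Theorem~\ref{connected} extends it to the whole group.

\begin{proposition}\label{positive}
An element $g\in A$ is positive if and only if $g\Pi\in\D^{\le0}$. Equivalently, $\Omega_0(g\Pi)=\{z\in A\mid z\po g\}$ for all $g$.
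\end{proposition}

\begin{proof}
We first show that if $a\in A^+$ and $\sigma_s^{-1}a\Pi\in\D^{\le0}$, then $\sigma_s\po a$. We use induction on the length of $a$. By Lemma~\ref{cap}, $M=H^0(a\Pi)$ has no simple quotient over $s$. Hence $a\ne1$, and we may assume $\sigma_t\po a$ with $t\ne s$. Then $M$ has no simple quotient over $t$ either.

If $m_{st}<\infty$, then $\Delta_{\{s,t\}}^{-1}a\Pi\in\D^{\le0}$. Applying the induction hypothesis to the successive letters of $\Delta_{\{s,t\}}=\sigma_t\sigma_s\cdots$ after the first, we get $\Delta_{\{s,t\}}\po a$.

Suppose that $m_{st}=\infty$. A double edge over $\{s,t\}$ supports cyclic nilpotent modules of arbitrarily large finite dimension: take strings that go forward along one edge and back along the other. By (T1), the image of $M\to\Pi$ has finite codimension. So $M$ has a non-zero map to one of these modules, and therefore a simple quotient over $s$ or $t$. This is a contradiction.

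Thus $(A^+)^{-1}$ is a subset of $\Omega_0(\Pi)$ that no edge of $\Omega_0(\Pi)$ leaves. By Theorem~\ref{connected} the two sets are equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lattice}]
The common lower bounds of $g_1$ and $g_2$ form the set $\Omega=\Omega_0(g_1\Pi\oplus g_2\Pi)$. For $z\in\Omega$, the greatest element of $\Omega$ above $z$ is $\mu(z)=z(z^{-1}g_1\wedge z^{-1}g_2)$, where the gcd is taken in $A^+$. It is a maximal element of $\Omega$. If $z\po z'$ in $\Omega$, then $\mu(z')\po\mu(z)$, so $\mu(z')=\mu(z)$. By Theorem~\ref{connected}, $\mu$ is constant, and its value is the greatest lower bound $g_1\wedge g_2$. The automorphism $\sigma_s\mapsto\sigma_s^{-1}$ reverses $\po$, which gives least upper bounds $g_1\vee g_2$.

Finally, writing $c=ab^{-1}$ with $a,b\in A^+$ amounts to choosing a common upper bound $b$ of $1$ and $c^{-1}$. Cancelling a common suffix amounts to passing to a smaller one. So the $pn$-normal form is the unique expression with
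\begin{equation}\label{den}
b=1\vee c^{-1}.\qedhere
\end{equation}
\end{proof}

\section{Conjugating standard parabolic subgroups}

We now prove Theorem~\ref{ribbon} by lowering a conjugator one cell at a time. Inside a cell we use Theorem~\ref{cumplido}, together with the following known case.

\begin{proposition}[Paris, 1997; Godelle, 2003a]\label{sph}
If $A$ is of spherical type and $g^{-1}A_Xg=A_Y$, then $g\in A_X\Ribb(X,Y)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{ribbon}]
The condition is clearly sufficient, and the last assertion follows from the first. Suppose that $gA_Yg^{-1}\subseteq A_X$. Take $F=X$ and $E=L_\circ$. Left multiplication by $A_X$ then preserves each $\Omega_N(E)$ and the modules $M(\cdot)$. Let $N\ge0$ be least with $g\in\Omega=\Omega_N(E)$. We use lexicographic induction on the pair $(N,h(g))$, for all $Y$ at once.

If the pair is $(0,0)$, Corollary~\ref{stab} gives $g\in A_X$. Then $Y\subseteq X$ and we take $Z=Y$. Otherwise it is enough to find $u\in A_Y\Ribb(Y,Y')$, for some $Y'$, such that $gu$ has a smaller pair. Indeed, induction gives $gu\in A_X\Ribb(Z,Y')$ with $Z\subseteq X$, and then $g\in A_X\Ribb(Z,Y)A_Y=A_X\Ribb(Z,Y)$.

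Put $T=T(g)$ and $Y_1=Y\cap T$. For $s\in Y$ we have $g\sigma_s\in A_Xg$, so $g\sigma_s\in\Omega$ and $x(g\sigma_s)=x(g)$. By Lemma~\ref{cells}(4), no element of $Y\setminus T$ is adjacent to $T$. Call $u\in A_T$ \emph{good} if $u^{-1}A_{Y_1}u$ is standard. The elementary ribbons of $A_T$ remain elementary ribbons when $Y\setminus T$ is added to their ends. So, by Proposition~\ref{sph}, a good element lies in some $A_Y\Ribb(Y,Y')$.

If $h(g)=0$, then $N\ge1$, and the good element $\Delta_T^{-1}$ lowers $N$ by Lemma~\ref{kill}.

Suppose that $h(g)>0$. We have $1\in\Omega$ and $h(1)=0$, so Theorem~\ref{connected} and Proposition~\ref{peak} give a low element $gu_1$ of $R(g)$. In the lattice $A_T$, put
$$u=u_1\vee c_{Y_1}^{-1}u_1=u_1\bigl(1\vee(u_1^{-1}c_{Y_1}u_1)^{-1}\bigr).$$
By \eqref{den} and Theorem~\ref{cumplido}, applied in $A_T$ to $u_1^{-1}A_{Y_1}u_1$, the element $u$ is good. Write $u^{-1}A_{Y_1}u=A_{Y_2}$. Since $gc_{Y_1}^{-1}u_1\in A_Xgu_1\subseteq\Omega$, Lemma~\ref{ideal} gives $z=gu\in\Omega$. By Proposition~\ref{lowconn}, $\psi_z$ takes a negative value.

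For $s\in Y_2$ we have $z\sigma_s\in A_Xz$, so $\psi_{z\sigma_s}=\psi_z$. By Lemma~\ref{psi}(1), $\psi_z$ is invariant under $W_{Y_2}$. As it is convex, averaging gives a vector $\eta$ fixed by $W_{Y_2}$ with $\psi_z(\eta)<0$. Write $\eta=w\theta$ with $\theta\in C$. Let $W_J$ be the stabilizer of $\theta$, and take $w$ shortest in $wW_J$. For $s\in Y_2$ we have $sw\in wW_J$. Comparing lengths, $sw=wt$ for some $t\in J$, and this element is longer than $w$. Hence $\overline w^{\,-1}\sigma_s\overline w=\sigma_t$, so $u\overline w$ is good. Finally, $gu\overline w$ is low by Lemma~\ref{psi}(2), so it has a smaller pair.
\end{proof}

The description of the conjugators between sets of generators follows.

\begin{corollary}
If $g^{-1}\{\sigma_s\}_{s\in X}\,g=\{\sigma_s\}_{s\in Y}$, then $g$ is a product of powers of the Garside elements of the spherical components of $X$ and of an element of $\Ribb(X,Y)$.
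\end{corollary}

\begin{proof}
By Theorem~\ref{ribbon} we may assume that $g\in A_X$ and $Y=X$, and then that $X=S$ is connected. If $S$ is spherical, $g$ is a power of $\Delta_S$ (Brieskorn and Saito, 1972). Otherwise no elementary ribbon starts or ends at $S\setminus\{s\}$. As $g$ standardizes $A_{S\setminus\{s\}}$, Theorem~\ref{ribbon} gives $g\in\bigcap_sA_{S\setminus\{s\}}=\{1\}$.
\end{proof}

\section{Standardizing a parabolic subgroup}

We begin by reducing Theorem~\ref{main} to the case where $X$ is spherical.

\begin{lemma}\label{reduce}
In Definition~\ref{defc}, $\widehat A$ and $c_P$ depend only on $P$. If $X_\infty\ne\emptyset$, so does $\widehat P=\alpha\widehat A_{X_f\cup\{0\}}\alpha^{-1}$. In that case $c_P=c_{\widehat P}$ and $\St(\widehat P)=\St(P)\langle\sigma_0\rangle$.
\end{lemma}

\begin{proof}
Suppose that $g^{-1}A_Xg=A_Y$, so that $g\in A_X\Ribb(X,Y)$. If $X$ is spherical, then $A_X$ centralizes $c_X$, and a ribbon carries the generators of $A_X$ to those of $A_Y$. So $g^{-1}c_Xg=c_Y$, and $c_P$ is well defined.

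In general, an elementary ribbon at $X$ involves only a spherical component of some $X\cup\{t\}$. This component lies in $X_\infty^\perp$. Hence $Y_\infty=X_\infty$, and $\St(P)\subseteq\alpha(A_{X_\infty}\times A_{X_\infty^\perp})$.

Let $X_\infty\ne\emptyset$, and consider a subset of $S\cup\{0\}$ in which $0$ is an isolated vertex. An elementary ribbon at this subset cannot involve a generator $t$ with $m_{0t}=\infty$, and $0$ is again isolated at its other end. So Theorem~\ref{ribbon} for $\widehat A$ gives $\St(\widehat P)\subseteq\alpha(A_{X_\infty}\times A_{X_\infty^\perp}\times\langle\sigma_0\rangle)$.

For $(u_1,u_2,\sigma_0^n)$ in this direct product, $\alpha u_1u_2$ standardizes $P$ if and only if $u_2^{-1}A_{X_f}u_2$ is standard. The same condition says that $\alpha u_1u_2\sigma_0^n$ standardizes $\widehat P$. Moreover, if $\alpha u_1u_2$ conjugates $P$ to $A_Y$, it conjugates $\widehat P$ to $\widehat A_{Y_f\cup\{0\}}$. This proves the remaining claims.
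\end{proof}

Let $J\subseteq S\times\Lambda$ be spherical. For $i\in J$, the generator $\tau_i$ is a suffix of $\delta_J$, so (T2) and (T3) give $\delta_JL_i\in\D^{\le-1}$. Taking shifts and extensions, we obtain
\begin{equation}\label{shift}
\delta_JB\in\D^{\le n-1}\quad\text{for every finite complex $B\in\D^{\le n}$ supported on $J$.}
\end{equation}
The complex $\delta_JB$ is again finite and supported on $J$.

\begin{proposition}\label{criterion}
Let $X$ be spherical and $g\in A$. Then $g^{-1}A_Xg$ is standard if and only if $g^{-1}c_Xg$ is positive.
\end{proposition}

\begin{proof}
Necessity was seen in the proof of Lemma~\ref{reduce}. Suppose that $a=g^{-1}c_Xg$ is positive, and let $Z$ be the set of indices of its letters.

We first show that $|Z|=|X|$. Let $G$ be the free abelian group on the reflections of $W$, on which $W$ acts by conjugation. There is a homomorphism $A\to G\rtimes W$ with $\sigma_s\mapsto([s],s)$. It sends a positive word $\sigma_{s_1}\cdots\sigma_{s_n}$ to $(\sum_k[t_k],s_1\cdots s_n)$, where $t_k=s_1\cdots s_k\cdots s_1$. For a reduced word the $t_k$ are the inversions, which is why the relations hold. The element $c_X^2$ goes to $(m\sum[r],1)$, where $m>0$ and $r$ runs over the reflections of $W_X$. Let $w$ be the image of $g$ in $W$. Then the $t_k$ of a positive word for $a^2$ are exactly the reflections of $w^{-1}W_Xw$. They generate the same group as the $s_k$, so $w^{-1}W_Xw=W_Z$. Hence $|Z|=|X|$.

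Now take $F=Z$ and $K=gL_\circ$. Since $a\in A_Z$, we have $c_XK\cong K$. For $i$ over $X$ and any $k$, \eqref{shift} gives
$$\Hom(L_i,K[k])\cong\Hom(c_X^nL_i,K[k])=0\quad\text{for large $n$.}$$
So $\mathbf R\!\Hom(L_i,K)=0$, and therefore $\tau_i^{-1}K\cong K$. Thus $A_X$ fixes $K$, and Corollary~\ref{stab} gives $g^{-1}A_Xg\subseteq A_Z$. By Theorem~\ref{ribbon}, $g^{-1}\in A_Z\Ribb(Z',X)$ with $Z'\subseteq Z$. Since $|Z'|=|X|=|Z|$, we get $Z'=Z$ and $g^{-1}A_Xg=A_Z$.
\end{proof}

To produce a positive standardizer from a $pn$-normal form, we need a version of \eqref{shift} that is invariant under $A$.

\begin{lemma}\label{key}
Let $X$ be spherical, $z\in A$ and $\U=z\D^{\le0}$. If $B\in\U$ is finite and supported over $X$, then $c_XB\in\U[1]$.
\end{lemma}

\begin{proof}
There are no morphisms of any degree between simple modules at distinct vertices that are not joined. So $B$ splits along the components of $\widetilde X$, and we may assume that it is supported on one component $J$. Let $\T$ be the class of finite complexes supported on $J$, and put $\T^{\le n}=\T\cap\D^{\le n}$ and $\delta=\delta_J$. If $c_X=\Delta_X^\varepsilon$, then $c_X$ acts on the objects of $\T$ as $\delta^\varepsilon$.

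\emph{Step 1: $\T\cap\U=u\T^{\le0}$ for some $u\in\widetilde A_J$.} By (T3) and Lemma~\ref{cap}, there is $n\ge0$ with $\D^{\le-n}\subseteq\U\subseteq\D^{\le n}$. Let
$$\mathcal I=\{u\in\widetilde A_J\mid\T\cap\U\subseteq u\T^{\le0}\}.$$
By \eqref{shift}, $\delta^{-n}\in\mathcal I$, and $\delta^nL\in\T\cap\U$ for $L=\bigoplus_{i\in J}L_i$. So if $u\in\mathcal I$, then $\delta^{-n}u$ lies in $\{v\in\widetilde A_J\mid v^{-1}L\in\D^{\le0}\}$. This set contains $1$ and no generator. By Lemma~\ref{ideal}, all its elements are $\po1$. Thus $\mathcal I$ is bounded above by $\delta^n$, and it has a maximal element $u$.

For $i\in J$ we have $u\tau_i\notin\mathcal I$. By Lemma~\ref{cap}, there are $B_i\in\T\cap\U$ and a map $u^{-1}B_i\to L_i$ that is onto in degree $0$. Its cone lies in $\T^{\le-1}$. So for $k\ge0$, the inclusion $u\T^{\le-k-1}\subseteq\U$ implies $uL_i[k]\in\U$ for all $i\in J$, and hence $u\T^{\le-k}\subseteq\U$. The inclusion holds for large $k$, so by descending induction $u\T^{\le0}\subseteq\U$.

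\emph{Step 2: conjugation by $\delta^\varepsilon$ on $\widetilde A_J$ is induced by an automorphism $\gamma$ of $Q$ that preserves $J$ and the fibre over each $s\in S$.} If $\varepsilon=2$, take the identity. If $\varepsilon=1$, then $\Delta_X$ commutes with each $\sigma_s$, $s\in X$. So $\delta$ induces a fibre-preserving automorphism $\nu$ of $J$.

The graph $J$ lies over a component of $X$. By the classification of finite Coxeter groups, this component is a tree with at most one label $m_{st}\ge4$. If it has none, $J$ meets each fibre at most once and $\nu$ is trivial. Otherwise $J$ consists of one path over $\{s,t\}$, with a copy of the corresponding side of the tree attached at each vertex. Then $\nu$ is determined by its restriction to the path, which is the identity or the reversal. In the latter case, take for $\gamma$ the map $\lambda_{st}\mapsto m_{st}-\lambda_{st}$.

\emph{Step 3.} The automorphism $\gamma$ acts on $\D$, preserves each $\D^{\le n}$, and satisfies $\gamma\tau_i\cong\tau_{\gamma(i)}\gamma$. So it commutes with the action of $A$ and preserves $\U$. By \eqref{shift},
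$$\delta^\varepsilon u\,\T^{\le0}=\gamma(u)\delta^\varepsilon\,\T^{\le0}\subseteq\gamma(u)\T^{\le-1}=\gamma(u\T^{\le0})[1]\subseteq\U[1].$$
Since $B\in u\T^{\le0}$, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $P=\alpha A_X\alpha^{-1}$ and $c=c_P$. Assume first that $X$ is spherical. Statement 1 is Proposition~\ref{criterion}; it says that $g\in\St(P)$ if and only if $g\po cg$.

If $g$ is a positive standardizer, then $cg$ is positive, so $g$ is a common upper bound of $1$ and $c^{-1}$. By Theorem~\ref{lattice} and \eqref{den}, $c$ has a $pn$-normal form $ab^{-1}$, and $b\po g$.

Conversely, let $c=ab^{-1}$ be in $pn$-normal form. It remains to show that $b$ is a standardizer. Put $\U=\alpha^{-1}\D^{\le0}$ and $K=\alpha^{-1}b\Pi$. Both $K$ and $c_XK=\alpha^{-1}a\Pi$ lie in $\U$. By (T1) there is a triangle $c_XK\to K\to B$ in which $B$ is finite and supported over $X$. Then $B\in\U$, and Lemma~\ref{key} gives $c_XB[-1]\in\U$. The triangle
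$$c_XB[-1]\to c_X^2K\to c_XK$$
shows that $c_X^2K\in\U$, that is, $c^2b\Pi\in\D^{\le0}$. By Proposition~\ref{positive}, $c^2b$ is positive, so $c^{-1}\po cb$. We also have $1\po a=cb$. Therefore $b=1\vee c^{-1}\po cb$, and $b\in\St(P)$.

Now let $X_\infty\ne\emptyset$. We apply the case just proved to $\widehat P\subseteq\widehat A$, and use Lemma~\ref{reduce}. Statement 1 is immediate. The retraction $\pi\colon\widehat A\to A$ that kills $\sigma_0$ preserves positivity and maps $\St(\widehat P)$ onto $\St(P)\subseteq\St(\widehat P)$. This gives statement 2. If $b=g\sigma_0^n$, with $g\in\St(P)$, is the minimal standardizer of $\widehat P$, then $n\ge0$ and $g=\pi(b)$ is a positive standardizer of $\widehat P$. Minimality forces $n=0$. So $b\in A^+$, and applying $\pi$ shows that $b$ is a prefix in $A$ of every positive standardizer of $P$.
\end{proof}

We finish by extending the sublattice property proved by Lee and Lee (2008) and by Cumplido (2019).

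\begin{corollary}
Let $P$ be a parabolic subgroup of any Artin-Tits group, and let $g,g'\in\St(P)$. If $g$ and $g'$ have a common lower bound, then $g\wedge g'\in\St(P)$. If they have a common upper bound, then $g\vee g'\in\St(P)$.
\end{corollary}

\begin{proof}
In $\widehat A$, the relations $g\po c_Pg$ and $g'\po c_Pg'$ give $g\wedge g'\po c_Pg\wedge c_Pg'=c_P(g\wedge g')$, and likewise for $\vee$. This settles the case $\widehat A=A$. Otherwise, the order-preserving retraction $\pi$ sends the gcd and the lcm in $\widehat A$ to those in $A$, and it sends $\St(\widehat P)$ to $\St(P)$.
\end{proof}

\begin{remark}
If $P=\alpha A_X\alpha^{-1}$ is given with $\alpha$ positive, write $c_P=\alpha c\,\alpha^{-1}$ with $c$ as in Definition~\ref{defc}. The minimal standardizer is then found in the monoid $\widehat A^+$, by removing from $\alpha$ the greatest common suffix of $\alpha c$ and $\alpha$. For arbitrary $\alpha$, we do not give an algorithm that decides whether $c_P$ has a $pn$-normal form.
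\end{remark}

\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Baumann, P., Kamnitzer, J., and Tingley, P. 2014. Affine Mirkovi\'c--Vilonen polytopes. \emph{Publ. Math. IH\'ES} 120.
\item Blufstein, M., and Paris, L. 2023. Parabolic subgroups inside parabolic subgroups of Artin groups. \emph{Proc. Amer. Math. Soc.} 151.
\item Bourbaki, N. 1968. \emph{Groupes et alg\`ebres de Lie}, Chapters IV--VI. Hermann.
\item Brav, C., and Thomas, H. 2011. Braid groups and Kleinian singularities. \emph{Math. Ann.} 351.
\item Brieskorn, E., and Saito, K. 1972. Artin-Gruppen und Coxeter-Gruppen. \emph{Invent. Math.} 17.
\item Buan, A. B., Iyama, O., Reiten, I., and Scott, J. 2009. Cluster structures for 2-Calabi--Yau categories and unipotent groups. \emph{Compos. Math.} 145.
\item Crisp, J. 1999. Injective maps between Artin groups. In \emph{Geometric Group Theory Down Under}. De Gruyter.
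\item Cumplido, M. 2019. On the minimal positive standardizer of a parabolic subgroup of an Artin-Tits group. \emph{J. Algebraic Combin.} 49. arXiv:1708.09310.
\item Cumplido, M. 2022. The conjugacy stability problem for parabolic subgroups in Artin groups. arXiv:2107.13372.
\item Dehornoy, P. 2016. Multifraction reduction II: Conjectures for Artin-Tits groups. arXiv:1606.08995.
\item Garnier, O., Heng, E., Licata, A., and Yacobi, O. 2025. Normalisers of parabolic subgroups of Artin--Tits groups and Tits cone intersections. arXiv:2509.21915.
\item Godelle, E. 2003a. Normalisateur et groupe d'Artin de type sph\'erique. \emph{J. Algebra} 269.
\item Godelle, E. 2003b. Parabolic subgroups of Artin groups of type FC. \emph{Pacific J. Math.} 208.
\item Godelle, E. 2007. Artin-Tits groups with CAT(0) Deligne complex. \emph{J. Pure Appl. Algebra} 208.
\item Heng, E., and Licata, A. 2024. Stability conditions on Calabi--Yau categories associated to Coxeter groups. Preprint.
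\item Lee, E.-K., and Lee, S.-J. 2008. A Garside-theoretic approach to the reducibility problem in braid groups. \emph{J. Algebra} 320.
\item OpenAI. 2026a. Harmonic heights and the Artin $K(\pi,1)$ conjecture. Preprint, github.com/openai/math.
\item OpenAI. 2026b. Parabolic intersections in Artin groups. Preprint, github.com/openai/math.
\item Paris, L. 1997. Parabolic subgroups of Artin groups. \emph{J. Algebra} 196.
\item Paris, L. 2002. Artin monoids inject in their groups. \emph{Comment. Math. Helv.} 77.
\item van der Lek, H. 1983. \emph{The homotopy type of complex hyperplane complements}. Ph.D. thesis, Nijmegen.
\end{list}}

\end{document}
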